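\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\n}{\mathbf n}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}

\begin{document}

\title[Unique continuation for $W^{1,p}$ coefficients]{Strong unique continuation in three dimensions for $W^{1,p}$ coefficients, $p>3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a second order elliptic operator in three dimensions has the strong unique continuation property if its real leading coefficients lie in $W^{1,p}$, and its lower order coefficients in $L^p$, for some $p>3$. This is the whole subcritical range, and the leading matrix may be anisotropic. We also prove a three-ball inequality of H\"older type.

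For general matrices, the available results require Lipschitz coefficients or an Osgood modulus of continuity. Our coefficients need only be H\"older continuous, and H\"older continuity alone is known to be insufficient.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

How regular must the leading coefficients of an elliptic operator be for unique continuation to hold? This paper answers the question for Sobolev coefficients in three dimensions, apart from the critical exponent. We consider complex-valued solutions $u\in H^2_{\rm loc}(\Omega)$ of
\begin{equation}\label{ineq}
|A:\nabla^2u|\le W\,(|\nabla u|+|u|)
\end{equation}
in a connected open set $\Omega\subset\R^3$. Here $A$ is real, symmetric, continuous and positive definite, and
\begin{equation}\label{hyp}
A\in W^{1,p}_{\rm loc}(\Omega),\qquad 0\le W\in L^p_{\rm loc}(\Omega),\qquad p>3.
\end{equation}
We say that $u$ vanishes to infinite order at $x_0$ if $\|u\|_{L^2(B(x_0,r))}=O(r^N)$ as $r\to0$ for every $N$. Strong unique continuation is the assertion that this forces $u\equiv0$.

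In the plane, bounded measurable coefficients suffice; see \cite{Al} and its references. In dimension $d\ge3$, Lipschitz coefficients suffice by the theorem of Aronszajn, Krzywicki and Szarski \cite{AKS}; see also \cite{GL}. The examples of Pli\'s \cite{Pl}, Miller \cite{Mi} and Mandache \cite{Man} show that a nonzero solution can vanish on an open set when the coefficients are H\"older continuous of every order less than one. Recently Jeznach \cite{Je} proved strong unique continuation for coefficients with an Osgood modulus of continuity satisfying mild extra conditions, which include the log-Lipschitz case. By \cite{Man}, this is essentially the best that a modulus of continuity can give.

Sobolev regularity is a different kind of hypothesis. It allows $\nabla A$ to be large, provided this happens on a small set. For scalar $A=aI$ the equation $\divg(A\nabla u)=0$ becomes $\Delta u=-\nabla\log a\cdot\nabla u$. The theorems of Wolff \cite{Wo} and of Koch and Tataru \cite{KT} on gradient potentials then give strong unique continuation for $a\in W^{1,p}$, $p>d$. Scalar H\"older conductivities are studied in \cite{Sc}. The reduction to a gradient potential is unavailable for matrices, and the effect of additional structure on $A$ is raised as an open question in \cite[\S1.1]{Je}. We know of no published result for general $W^{1,p}$ matrices with $p<\infty$ and $d\ge3$.

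\subsection{Main results and method}

\begin{theorem}\label{main}
Assume \eqref{hyp}, and let $u\in H^2_{\rm loc}(\Omega)$ satisfy \eqref{ineq}. If $u$ vanishes to infinite order at a point, or vanishes on a set of positive measure, then $u\equiv0$.

The same holds for weak solutions $u\in H^1_{\rm loc}(\Omega)$ of $\divg(A\nabla u)=b\cdot\nabla u+cu$, where $A\in W^{1,p}_{\rm loc}$ is real and elliptic, not necessarily symmetric, and $b,c\in L^p_{\rm loc}$.
\end{theorem}

The norms in \eqref{hyp} are scale invariant at $p=3$. For $p<3$ the statement fails already with $A=I$: the function $\exp(-|x|^{-\epsilon})$ satisfies \eqref{ineq} in the unit ball with $W=C|x|^{-1-\epsilon}$. We make no claim about $p=3$ or about higher dimensions.

The quantitative form of the result is as follows. Write $B_r=B(0,r)$.

\begin{theorem}\label{three}
For $p>3$ and $0<\vartheta<1/2$ there are $\delta_0,C>0$ with the following property. If
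\begin{equation}\label{small}
\|A-I\|_{L^\infty(B_1)}+\|\nabla A\|_{L^p(B_1)}+\|W\|_{L^p(B_1)}\le\delta_0,
\end{equation}
then every solution $u\in H^2(B_1)$ of \eqref{ineq} satisfies
\[
\|u\|_{L^2(B_{1/2})}\le C\|u\|_{L^2(B_{1/4})}^{\vartheta}\|u\|_{L^2(B_1)}^{1-\vartheta}.
\]
\end{theorem}

The starting point is Wolff's osculation method \cite{Wo}. One multiplies a solution by $e^{k\cdot x}$ and chooses $k$ so that the product concentrates where the coefficients are small on average. For gradient potentials this is done once. For leading coefficients the weight must also be corrected, so we repeat the choice along a nested sequence of thin plates.

Two facts make the iteration possible. First, Lemma \ref{select} finds a smaller region of concentration with a gain, and the gain is available exactly when $p>3$. Its proof combines Wolff's idea with the cap covering arguments of convex geometry \cite{ELR,BL}. Second, a plate in $\R^3$ is essentially two-dimensional. After dilating its thin direction, the normal derivative of $A$ becomes small, and the tangential derivatives can be removed by harmonic functions and isothermal coordinates. On the last plate an $L^2$ Carleman estimate, proved by the positive commutator method \cite{Ho}, gives a contradiction.

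Section \ref{s:main} proves both theorems from two propositions. These are established in Sections \ref{s:select}--\ref{s:carl}.

\section{Preliminaries}

Constants $C,c>0$ may depend on $p$ and may change from line to line. We write $\|\cdot\|_2$ for the norm of $L^2(\R^3)$, $|H|$ for the operator norm of a matrix, and
\[
\|f\|_E=\Big(\fint_E|f|^p\Big)^{1/p}.
\]
If $K$ is an ellipsoid centered at $0$, then $K^\circ$ is its polar. Dilates of plates and ellipsoids are taken about their centers.

\subsection{Two standard estimates}

Under \eqref{small} with $\delta_0$ small, interior $H^2$ estimates \cite[Chapter 9]{GT} and Sobolev's inequality give, for solutions of \eqref{ineq} and $\theta<1$, $r\le1$,
\begin{equation}\label{int}
\sum_{j=0}^2r^j\|\nabla^ju\|_{L^2(B_{\theta r})}+r^{3/2}\|u\|_{L^\infty(B_{\theta r})}\le C_\theta\|u\|_{L^2(B_r)}.
\end{equation}

We also use a classical Carleman inequality; compare \cite{ABG}. Let $\tau\ge2$ be an integer. Let $U\in H^2$ have compact support, with $|x|^{-N}\nabla^jU\in L^2$ for all $N$ and $j\le2$. Then
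\begin{equation}\label{flat}
\sum_{j=0}^2\tau^{1-j}\big\||x|^{j-\tau}\nabla^jU\big\|_2\le C\big\||x|^{2-\tau}\Delta U\big\|_2 .
\end{equation}
Indeed, on $|x|^zY_m$, with $Y_m$ a spherical harmonic of degree $m$, the operator $|x|^2\Delta$ acts by $(z-m)(z+m+1)$. On the line $\operatorname{Re}z=\tau-3/2$ this has modulus at least $c\tau^{1-j}(|z|+m+1)^j$ for $j=0,1,2$. Plancherel's theorem for the Mellin transform gives \eqref{flat}.

\subsection{Plates, weights and configurations}

A \emph{plate} with center $x_E$ and unit normal $e$ is a set
\[
E=\{x_E+x'+ye:\ x'\perp e,\ |x'|<l,\ |y|<w\},\qquad 0<w\le l .
\]
We put $R=l/w$, denote the disc $\{|x'|<l\}$ by $D$, and write $\nabla'$ for the gradient in $x'$. The \emph{rescaled variables} are $X=x'/l$ and $Y=y/w$.

The matrix $A_e=A-(Ae\cdot e)^{-1}Ae\otimes Ae$ annihilates $e$. Its restriction to $e^\perp$ is the inverse of the metric that $A^{-1}$ induces on planes normal to $e$. Set
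\[
\sigma_e=\big(\det A_e|_{e^\perp}\big)^{-1/2}A_e,\qquad \Delta_e=\divg(\sigma_e\nabla\,\cdot\,).
\]
Thus $\Delta_e$ differentiates only along these planes.

Fix $\lambda\ge1$, a unit vector $\n$, and $\varkappa\in(0,3/4]$. Let $\mathcal C$ be the convex cone of symmetric matrices $H$ such that
\[
\tr_PH\ge\varkappa|H|\quad\text{for every two-dimensional subspace }P\ni\n ,
\]
where $\tr_P$ is the trace of the quadratic form restricted to $P$. A \emph{weight} on $E$ is a sum $\Phi+\Psi$, where $\Phi\in W^{2,p}(E)$ and $\Psi=\frac12H(x-x_E)\cdot(x-x_E)$ with $H\in\mathcal C$. We associate with it
\begin{gather*}
f=\lambda(|\nabla A|+W)+|\nabla\nabla'\Phi|+R^{-1}|\partial_y^2\Phi|+R\,|\Delta_e\Phi|,\\
\ve=(wl^2)^{2/3}\|f\|_E .
\end{gather*}
Morrey's inequality in the rescaled variables, and $w\le l$, give
\begin{equation}\label{morrey}
\osc_E\nabla\Phi+\lambda\osc_EA\le Cl\|f\|_E,\qquad wl\|f\|_E\le\ve .
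\end{equation}

\begin{definition}\label{conf}
Let $u$ solve \eqref{ineq} near $\overline E$, let $t\ge1$, and put
\[
\cD^2=(\lambda^2+R^2tw^{-2}+R^2W^2)|u|^2+|\nabla u|^2+R^2|Ae\cdot\nabla u|^2 .
\]
We call $(E,t,\Phi,H)$ a \emph{configuration} if the measure $e^{2\Phi+2\Psi}\cD^2dx$ on $E$ is nonzero and gives at most the fraction $e^{-t}$ of its mass to $E\setminus\frac18E$. We then write
\[
\omega=(t+|H|l^2)/w .
\]
\end{definition}

\section{Proof of the main results}\label{s:main}

The first proposition replaces a configuration by a smaller one. Primed symbols refer to the new configuration.

\begin{proposition}\label{descent}
There is $C_1=C_1(p)$, and for every $t_1\ge1$ there are $T,C_2,\ve_0>0$, such that the following holds when $|A-I|\le c(p)$. Suppose a configuration satisfies
\[
t\ge T,\qquad \ve\le\ve_0t,\qquad\omega\le\lambda,\qquad|\nabla\Phi(x_E)|\le2\lambda .
\]
Then there is a configuration with $E'\subset E$ and
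\[
t_1\le t'\le t/2,\qquad\omega'\le\omega/2,\qquad|\nabla\Phi'(x_{E'})-\nabla\Phi(x_E)|\le C_1\omega .
\]
Moreover, either $\ve'/t'\le\ve/t$, or else $t'<T$ and $\ve'/t'\le C_2\ve/t$.
\end{proposition}

The second rules out the last configuration of the sequence.

\begin{proposition}\label{last}
There are $\delta\in(0,c(p))$ and $t_1$, depending only on $p$ and $\varkappa$, such that when $|A-I|\le\delta$ no configuration satisfies
\[
t\ge t_1,\qquad\ve\le\delta,\qquad\omega\le\delta\lambda,\qquad|\nabla\Phi(x_E)-\lambda\n|\le\delta\lambda .
\]
\end{proposition}

\subsection{A weighted inequality}

\begin{theorem}\label{mass}
Let $O\subset B_1$ be open and $K\subset O$ compact. Let $\varphi_0$ be smooth near $\overline O$, with $\nabla\varphi_0\ne0$ and $\tr_P\nabla^2\varphi_0>0$ on $\overline O$ for all planes $P\ni\nabla\varphi_0$. There are $\delta_0,\tau_0>0$ such that, if \eqref{small} holds and $\tau\ge\tau_0$, every solution $u\in H^2(B_1)$ of \eqref{ineq} satisfies
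\[
\int_Kdm\le\int_{O\setminus K}dm,\qquad dm=e^{2\tau\varphi_0}\big((\tau^2+W^2)|u|^2+|\nabla u|^2\big)dx .
\]
\end{theorem}

\begin{proof}
Let $3c_0>0$ be a lower bound for the traces in the hypothesis, and put $\varkappa=\min\{3/4,\,c_0/(c_0+\sup|\nabla^2\varphi_0|)\}$. Take $\delta,t_1$ from Proposition \ref{last}, and then $T,C_2,\ve_0$ from Proposition \ref{descent}. We choose $\rho$ small, then $\delta_0$ small and $\tau_0$ large. In this proof constants may depend on $\varphi_0$, $K$ and $O$.

Suppose that the inequality fails. Then $m(B(x_0,\rho/100))\ge c(\rho)m(O)>0$ for some $x_0\in K$. Let $E\subset O$ be a plate centered at $x_0$ with $w=l=\rho$. Let $\Phi$ be the first order Taylor polynomial of $\tau\varphi_0$ at $x_0$. Define
\[
\lambda\n=\nabla\Phi,\qquad H=\tau(\nabla^2\varphi_0(x_0)-c_0I)\in\mathcal C,\qquad t=c_0\tau\rho^2/200 .
\]
On $E$ we have
\[
\Phi+\Psi-\tau\varphi_0=-\tfrac12c_0\tau|x-x_0|^2(1+O(\rho)),
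\]
and $e^{2\tau\varphi_0}\cD^2dx$ is comparable to $dm$ uniformly in large $\tau$. Hence $(E,t,\Phi,H)$ is a configuration with $t\ge T$. It satisfies $\omega\le C\rho\lambda$ and $\ve/t\le C\rho^{-3/p}\delta_0$. We may therefore arrange
\[
(1+2C_1)\omega\le\delta\lambda,\qquad \ve/t\le\min\{\ve_0,\ \delta/((1+C_2)T)\}.
\]
Apply Proposition \ref{descent} repeatedly until $t<T$. The gradient at the center moves by at most $\delta\lambda$ in total, and $\ve/t$ can increase only at the last step. The final configuration contradicts Proposition \ref{last}.
\end{proof}

\subsection{Proof of Theorem \ref{three}}

For small $\epsilon>0$, apply Theorem \ref{mass} with $\varphi_0=|x|^{-\epsilon}$ and
\[
O=\{\tfrac{1-2\epsilon}4<|x|<1-\epsilon\},\qquad K=\{\tfrac{1-\epsilon}4\le|x|\le1-2\epsilon\}.
\]
The relevant traces equal $\epsilon^2|x|^{-\epsilon-2}>0$. Estimating both components of $O\setminus K$ by \eqref{int}, we obtain
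\[
\|u\|_{L^2(B_{1/2})}\le C\big(e^{-\tau a}\|u\|_{L^2(B_1)}+e^{\tau b}\|u\|_{L^2(B_{1/4})}\big),
\]
where $a=2^\epsilon-(1-2\epsilon)^{-\epsilon}$ and $b=4^\epsilon(1-2\epsilon)^{-\epsilon}-2^\epsilon$. After enlarging $C$, this holds for all $\tau\ge0$. Optimizing in $\tau$ gives the three-ball inequality with exponent $a/(a+b)$, and hence with every smaller exponent. Since $a/(a+b)\to1/2$ as $\epsilon\to0$, the theorem follows. \qed

\subsection{Proof of Theorem \ref{main}}

Suppose that $u$ vanishes to infinite order at a point. After an affine change of variables, the point is $0$ and $A(0)=I$. Put $\alpha=1-3/p$. The rescaled coefficients $A(r\,\cdot)$ and $rW(r\,\cdot)$ satisfy \eqref{small} with $Cr^\alpha$ in place of $\delta_0$.

{\bf Step 1. An upper bound.} By \eqref{int}, the first two derivatives of $u$ also vanish to infinite order. Apply \eqref{flat} to $U=\chi u$, where $\chi=1$ on $B_{\rho/2}$ and $\chi$ is supported in $B_\rho$. On this ball, $|A-I|\le C\rho^\alpha$ and $\|W\|_{L^3}\le C\rho^\alpha$. Using $\|Wg\|_2\le C\|W\|_{L^3}\|\nabla g\|_2$ and \eqref{flat}, we find
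\[
\big\||x|^{2-\tau}\big(|A-I||\nabla^2U|+W(|\nabla U|+|U|)\big)\big\|_2\le C\tau\rho^\alpha\big\||x|^{2-\tau}\Delta U\big\|_2 .
\]
With $\tau=\lfloor c\rho^{-\alpha}\rfloor$ these terms are absorbed. Only the cutoff terms remain, and they are supported where $|x|\ge\rho/2$. Hence
\begin{equation}\label{upper}
\|u\|_{L^2(B_{\rho/4})}\le C_u2^{-\tau}\le C_u\exp(-c\rho^{-\alpha}).
\end{equation}

{\bf Step 2. A lower bound.} Choose $\vartheta<1/2$ with $(1-\vartheta)/\vartheta\le2^{\alpha/2}$. Choose $r_0$ so that Theorem \ref{three} applies at all scales $r\le r_0$, and put $r_j=2^{-j}r_0$. If $u\not\equiv0$ in $B_{r_1}$, that theorem shows that the numbers
\[
n_j=\log\big(\|u\|_{L^2(B_{r_j})}/\|u\|_{L^2(B_{r_{j+1}})}\big)
\]
are finite and satisfy $n_{j+1}\le2^{\alpha/2}n_j+C$. Thus $\|u\|_{L^2(B_{r_j})}\ge\exp(-C_ur_j^{-\alpha/2})$, contradicting \eqref{upper}. So $u=0$ in $B_{r_1}$. The radius $r_0$ is locally uniform in the base point, and connectedness gives $u\equiv0$.

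{\bf Step 3. The remaining assertions.} At a density point of the zero set of $u$, the $L^\infty$ bound in \eqref{int} gives $\|u\|_{L^2(B_{r/2})}=o(1)\|u\|_{L^2(B_r)}$. Hence $u$ vanishes to infinite order there. This argument is from \cite{FG}.

Finally, let $u$ solve the divergence form equation. The $W^{1,q}$ estimates for continuous coefficients improve the integrability of $\nabla u$, lowering $1/q$ by $1/3-1/p$ at each step, until $\nabla u\in L^6_{\rm loc}$. Difference quotients then give $u\in H^2_{\rm loc}$. Thus \eqref{ineq} holds for the symmetric part of $A$, with $W=C|\nabla A|+|b|+|c|$. \qed

\section{Selecting a region of concentration}\label{s:select}

This section concerns only measures. In the application, $\nu$ comes from the solution and $\mu$ from the coefficients.

\begin{lemma}\label{select}
For $p>3$ and $0<\eta<1/4$ there is $\Gamma\ge1$, and for every $t_0\ge10$ there is $T\ge t_0$, with the following property. Let $\nu\ne0$ and $\mu$ be finite measures on $B_2$, and suppose that
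\[
t\ge T,\qquad \nu(B_2\setminus B_{1/4})\le e^{-t}\nu(B_2).
\]
Then there are $|k|\le1$, $t'\ge t_0$, and an ellipsoid $Z\subset B_1$ with semi-axes $a_1\le a_2\le a_3$, such that:
\begin{enumerate}
\item[(i)] $e^{tk\cdot x}\nu$ gives at most the fraction $e^{-t'}$ of its mass to the complement of $10^{-3}Z$;
\item[(ii)] $\Gamma^{-1}\le ta_i^2/t'\le\Gamma$ for each $i$, $\ a_3^2\le\eta a_1$, and $t'\le\eta ta_1$;
\item[(iii)] the quantity $\mathcal R=(t/t')|Z|^{2/3}(\mu(Z)/|Z|)^{1/p}$ satisfies $\mathcal R\le\eta\mu(B_2)^{1/p}$, or else $t'<T$ and $\mathcal R\le\Gamma\mu(B_2)^{1/p}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $\mu(B_2)=1$, the case $\mu=0$ being easier. We will choose large constants $\Lambda,\Theta,T_1,T$, in that order. The constants $C,c$ are independent of these and of $\eta$. Put
\begin{gather*}
F(k)=t^{-1}\log\int e^{tk\cdot x}d\nu,\qquad z(k)=\nabla F(k),\\
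G(k,\xi)=F(k+\xi)-F(k)-z(k)\cdot\xi .
\end{gather*}
The function $F$ is smooth and convex, and $z(k)$ is the barycenter of $e^{tk\cdot x}\nu$. On $\cK=\overline{B_{1/4}}$ the hypothesis gives $|z(k)|\le1/2$.

{\bf Step 1. Two elementary facts.} Let $k_*+K\subset\cK$ be an ellipsoid with center $k_*$ on which $F(k)-x\cdot k$ oscillates by at most $s$. Then at least half of the points $k\in k_*+\frac14K$ satisfy
\begin{equation}\label{quad}
|(z(k)-x)\cdot\xi|\le Cs,\qquad G(k,\tau\xi)\le Cs\tau^2\qquad(\xi\in K,\ 0\le\tau\le\tfrac14).
\end{equation}
To see this, normalize $K=B_1$, $k_*=x=0$ and $s=1$. Convexity bounds $\nabla F$ on $B_{3/4}$, and hence bounds $\int_{B_{3/4}}\Delta F$. By the maximal inequality, at half of the points $k$ all averages of $\Delta F$ over $B(k,r)$, $r\le1/2$, are bounded. At such a point the nonnegative convex function $G(k,\cdot)$ has mean $O(r^2)$ on $B_r$. It is therefore $O(r^2)$ on $B_{r/2}$.

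Next, suppose that the second bound in \eqref{quad} holds at $k$. Then (i) holds with
\begin{equation}\label{cher}
Z=z(k)+\theta sK^\circ,\qquad t'=c\theta^2st,
\end{equation}
for any $\theta\le1$ such that $t'\ge2$. Indeed, the mean of $e^{t\xi\cdot(x-z(k))}$ with respect to $e^{tk\cdot x}\nu$ is $e^{tG(k,\xi)}$. Apply Chebyshev's inequality to the six semi-axis vectors $\xi$ of $\tau K$, where $\tau$ is a small fixed multiple of $\theta$.

{\bf Step 2. Choice of a scale.} By \eqref{quad} with $K=\cK$, there is a closed set $\cG\subset\overline{B_{1/16}}$ with $|\cG|\ge c$ on which $G(k,\xi)\le C|\xi|^2$ for $|\xi|\le1/16$. Let $m_0$ and $m$ be the images under $z$ of Lebesgue measure on $\cG$ and on $\cK$. The Besicovitch maximal inequality \cite[Theorem 2.19]{Mat} provides $x_0\in z(\cG)$ such that
\begin{equation}\label{bes}
(\mu+m)(B(x_0,r))\le Cm_0(B(x_0,r))\qquad\text{for all }r>0 .
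\end{equation}
Balls are closed in the rest of this proof.

Put $\rho_*=(T_1/t)^{1/2}$. Suppose first that $m_0(B(x_0,r))\le\Theta r^3$ for all $r\ge\rho_*$. Take $k\in\cG$ with $z(k)=x_0$, and use \eqref{cher} with $K=B_{\rho_*}$, $s=\rho_*^2$ and $\theta=1$. Then $Z=B(x_0,\rho_*)$, $t'=cT_1$ and $\mathcal R\le C\Theta^{1/p}$. If $T$ is large compared with $T_1/\eta^2$, we obtain (i), (ii) and the second alternative in (iii).

Otherwise, choose $\rho\ge\rho_*$ with $m_0(B(x_0,\rho))>\Theta\rho^3$, larger than half the supremum of such radii. Then $\rho\le C\Theta^{-1/3}$, and \eqref{bes} gives
\begin{equation}\label{growth}
(\mu+m)(B(x_0,r\rho))\le C\Theta r^3\rho^3\qquad(r\ge1).
\end{equation}

{\bf Step 3. Caps.} Put $s=\rho^2$. For $x\in\R^3$ define the convex set
\[
\Sigma(x)=\big\{k\in\cK:\ F(k)-x\cdot k\le s+\min_{k'\in\cK}(F(k')-x\cdot k')\big\}.
\]
If $s$ is replaced by $Ns$, with $N\ge1$, the resulting set lies in the $N$-fold dilate of $\Sigma(x)$ about a minimizer.

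Write $k_x+K_x\subset\Sigma(x)\subset k_x+3K_x$, using John's ellipsoid. Suppose that $k_x+\frac12K_x$ and $k_{x'}+\frac12K_{x'}$ share a point $k$. For $\xi\in\frac12K_{x'}$ we have $F(k+\xi)+F(k-\xi)-2F(k)\le2s$. Hence $k\pm\xi$ lie in the cap of height $4s$ at $x$, and so $K_{x'}\subset24K_x$. Consequently, from any family of caps with volumes bounded below we can select finitely many disjoint half-ellipsoids whose total volume is at least $c$ times that of the union of the caps.

Fix a large absolute constant $C_0$, and set
\[
r_j=C_0^{j+1},\qquad v_j=\Lambda^j(\rho/C_0)^3 .
\]
Let $\cG_j$ be the set of $k\in\cK$ such that $z(k)\in B(x_0,r_j\rho)$, and $\Sigma(z(k))$ contains a ball of radius $\rho/r_j$ and has volume at least $v_j$. The definition of $\cG$ gives $|\cG_0|\ge\Theta\rho^3$.

The caps $\Sigma(z(k))$, $k\in\cG_j$, cover $\cG_j$. Select disjoint half-ellipsoids as above and apply \eqref{quad} to each selected ellipsoid. We obtain a set $\cH_j$ with $|\cH_j|\ge c_1|\cG_j|$, where $c_1\in(0,1)$ is absolute. To each $k\in\cH_j$ is attached an ellipsoid $K$, for which \eqref{quad} holds and
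\begin{equation}\label{caps}
\begin{gathered}
|K|\ge v_j/27,\qquad K\supset B(0,\rho/(3r_j)),\\
\Sigma(z(k))\supset k+cK,\qquad z(k)\in B(x_0,r_{j+1}\rho).
\end{gathered}
\end{equation}
The last assertion follows from the first bound in \eqref{quad}, since $C_0$ is large. It follows that each $k\in\cH_j$ either lies in $\cG_{j+1}$ or satisfies $|\Sigma(z(k))|<v_{j+1}$.

If $\cG_j\ne\emptyset$, then $cv_j\le|\cH_j|\le C\Theta r_{j+1}^3\rho^3$ by \eqref{growth}. For $\Lambda\ge2C_0^3$ this bounds $j$ in terms of $\Theta$. Let $j$ be the largest index with $|\cG_j|\ge(c_1/2)^j\Theta\rho^3$, and put $\cH=\cH_j\setminus\cG_{j+1}$. Then
\begin{equation}\label{Hbig}
|\cH|\ge(c_1/2)^{j+1}\Theta\rho^3 .
\end{equation}
For $k\in\cH$, comparison of volumes in \eqref{caps} gives
\begin{equation}\label{centered}
|K|\le Cv_{j+1},\qquad\Sigma(z(k))\subset k+C\Lambda K .
\end{equation}

{\bf Step 4. Overlap.} For $k\in\cH$, let $Z_k$ and $t'$ be given by \eqref{cher} with $\theta=c_2\eta\Lambda^{-1}r_j^{-2}$, where $c_2$ is a small absolute constant. Let $x\in Z_k$. By \eqref{centered}, $|(x-z(k))\cdot\xi|\le s/2$ whenever $k+\xi\in\Sigma(z(k))$. By convexity, for all $k+\xi\in\cK$ this product is at most $\frac12\max\{s,G(k,\xi)\}$. Therefore
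\[
F(k+\xi)-F(k)-x\cdot\xi\ge\tfrac12(G(k,\xi)-s).
\]
This shows that $k\in\Sigma(x)$, and that $\Sigma(x)$ lies in the threefold dilate of $\Sigma(z(k))$ about $k$. Thus, for every $x$, the set $\{k\in\cH:x\in Z_k\}$ has measure at most $27v_{j+1}$. For any measure $\pi$, Fubini's theorem now gives
\begin{equation}\label{fub}
\int_\cH\pi(Z_k)\,dk\le27v_{j+1}\,\pi(B(x_0,2r_{j+1}\rho)).
\end{equation}

{\bf Step 5. Conclusion.} First take $\pi$ to be Lebesgue measure. Since $|Z_k|\ge c\theta^3\rho^6/v_{j+1}$, \eqref{Hbig} and \eqref{fub} imply $\Theta\le C(j,\Lambda,\eta)$. Hence $j$ is as large as we wish once $\Theta$ is large.

Next take $\pi=\mu$. By \eqref{growth} and \eqref{Hbig}, some $k\in\cH$ has $\mu(Z_k)\le C^{j+1}v_{j+1}$. For $Z=Z_k$ we get
\[
\frac t{t'}|Z|^{2/3}\le Cs|K|^{-2/3}\le C\Lambda^{-2j/3},\qquad
\frac{\mu(Z)}{|Z|}\le C(\Lambda,\eta)\,C^j\Lambda^{2j}.
\]
Therefore
\[
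\mathcal R\le C(\Lambda,\eta)\big(C\Lambda^{2/p-2/3}\big)^j .
\]
Since $p>3$, we can fix $\Lambda$ so that the base is at most $1/2$. We then fix $\Theta$ so large that $\mathcal R\le\eta$.

Because $K\subset\cK$, we have $a_1\ge\theta s$, while \eqref{caps} gives $a_3\le3\theta r_j\rho$. The last two inequalities in (ii) follow from the choice of $\theta$. They imply $a_3\le\eta$, so $Z\subset B_1$. By \eqref{caps} and \eqref{centered}, all semi-axes of $K$ are comparable to $\rho$, with constants depending only on $\Lambda$ and $\Theta$. This gives the first assertion in (ii). Finally, $t'\ge c\theta^2T_1\ge t_0$ when $T_1$ is large.
\end{proof}

\section{Passing to a smaller plate}\label{s:descent}

We prove Proposition \ref{descent}. We choose $\eta$ small depending on $p$, take $\Gamma$ from Lemma \ref{select}, and choose $t_0$ large depending on $\Gamma$ and $t_1$. The lemma then gives $T$. The number $\ve_0$ is chosen last. The constants $C$ below depend only on $p$.

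\subsection{The new plate}

Apply Lemma \ref{select} in the rescaled variables of $E$. Take $\nu$ to be the measure in Definition \ref{conf} and $d\mu=f^p\,dX\,dY$. Denote the resulting value of $t'$ by $t_*$. Return to the original variables, where the ellipsoid $Z\subset E$ has semi-axes $b_1\le b_2\le b_3$ in directions $e_1,e_2,e_3$. Let $\ell_1=\frac t2k\cdot(X,Y)$. We have
\begin{equation}\label{axes}
wa_1\le b_1\le wa_3,\qquad la_1\le b_2\le b_3\le la_3,\qquad a_3\le\Gamma a_1 .
\end{equation}

Put $h=10^{-3}$. Cut $hZ$ perpendicularly to $e_3$ into at most $2\Gamma$ pieces of length at most $2hb_2$. One piece carries at least $1/(4\Gamma)$ of the mass of $e^{2\ell_1}\nu$. Let $x_{E'}$ be its midpoint on the third axis, and define
\[
e'=e_1,\qquad w'=b_1/2,\qquad l'=b_2/2,\qquad t'=10^{-4}t_* .
\]
Then $E'\subset Z$. In coordinates along $e_1,e_2,e_3$ centered at $x_{E'}$, set
\[
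\psi=t_*b_2^{-2}\big(x_1^2+x_2^2-\tfrac14x_3^2\big).
\]
We have $\psi\le t_*/2$ on $E'$. On the chosen piece, which lies in $\frac18E'$, we have $\psi\ge-10^{-6}t_*$. On $hZ\cap(E'\setminus\frac18E')$ we have $x_2^2+x_3^2\ge b_2^2/256$, and hence $\psi\le-9t'$. It follows that
\begin{equation}\label{newconc}
\int_{E'\setminus\frac18E'}e^{2\ell_1+\psi}d\nu\le8\Gamma e^{-8t'}\int_{E'}e^{2\ell_1+\psi}d\nu .
\end{equation}

Put $H'=H+\frac12\nabla^2\psi$. The trace of $\operatorname{diag}(1,1,-1/4)$ on any plane is at least $3/4$, so $H'\in\mathcal C$. Write $\Psi+\psi/2=\Psi'+\ell_2$, with $\ell_2$ affine. Then
\begin{equation}\label{lin}
|\nabla(\ell_1+\ell_2)|\le C\omega,\qquad|\nabla'(\ell_1+\ell_2)|\le C\omega/R .
\end{equation}
By \eqref{axes} and (ii), we have $\omega'\le C\eta\omega$ and $t_1\le t'\le t/2$.

The ellipsoid $Z$ contains a concentric disc of radius $la_1$ normal to $e$, and it has half-width $b_1$ in the direction $e'$. Choosing the sign of $e'$ suitably, we get
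\begin{equation}\label{tilt}
\theta:=|e'-e|\le2\Gamma/R,\qquad\Gamma^{-1}\le R'/R\le\Gamma .
\end{equation}
By (ii), $t'/w'^2$ and $t/w^2$ are comparable within a factor $C\Gamma$. Consequently $\cD'$ and $\cD$ are pointwise comparable within a factor $C\Gamma^2$.

Set $\cM=\|f\|_{E'}$. Since $E'\subset Z$ and $2/3>1/p$, (iii) yields
\begin{equation}\label{gain}
\cM(w'l'^2)^{2/3}/t'\le C\eta\,\ve/t,
\end{equation}
or else $t'<T$ and the same bound holds with $\Gamma$ in place of $\eta$. In both cases
\begin{equation}\label{tiny}
\cM w'l'\le C\Gamma\ve_0t',\qquad l'\cM\le C\Gamma\ve_0\lambda .
\end{equation}

\subsection{The new weight}

Let $\Phi_1=\Phi+\ell_1+\ell_2$. We will find $\Phi'$ on $E'$ such that
\begin{equation}\label{goal}
\|f'\|_{E'}\le C\cM,\qquad\sup_{E'}|\Phi'-\Phi_1|\le C\Gamma^6\cM w'l' .
\end{equation}
It is essential that the first constant does not depend on $\Gamma$.

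{\bf Step 1. Tilting.} By \eqref{morrey} and \eqref{lin}, $|\nabla\Phi_1|\le C\lambda$ and $|\Delta_e\Phi_1|\le Cf/R$. The matrix $\sigma_e$ is a smooth function of $(A,e)$, and $\sigma_{e'}e\cdot e=O(\theta^2)$. Hence
\[
|\Delta_{e'}\Phi_1|\le C(R^{-1}+\theta+\theta^2R)f\le C\Gamma^3f/R' .
\]
For unit vectors $\xi,\xi'\perp e'$, \eqref{tilt} also gives
\begin{equation}\label{hess}
|\partial_\xi\partial_{\xi'}\Phi_1|\le C(1+\Gamma^2/R)f,\quad|\nabla\partial_\xi\Phi_1|\le C\Gamma f,\quad|\nabla^2\Phi_1|\le C\Gamma R'f .
\end{equation}
Thus $\osc_{E'}\nabla\Phi_1\le C\Gamma l'\cM$.

Until the end of Step 3, the variables $x',y,X,Y$ and the gradient $\nabla'$ refer to $E'$. Put $\kappa=\partial_y\Phi_1(x_{E'})$. If $R\ge\Gamma^2$, let $\phi(x')$ be the average of $\Phi_1$ in $y$. If $R<\Gamma^2$, so that $R'\le\Gamma^3$, let $\phi$ be the first order Taylor polynomial of $\Phi_1(\cdot,0)$ at the center. In either case,
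\begin{equation}\label{phi}
|\nabla\phi|\le C\lambda,\quad\|\nabla^2\phi\|_{E'}\le C\cM,\quad|\Phi_1-\phi-\kappa y|\le C\Gamma^6\cM w'l' .
\end{equation}

{\bf Step 2. A dilated equation.} Extend $\sigma=\sigma_{e'}$ by even reflection across $Y=\pm1$, so that it has period $4$ in $Y$. On the smooth cylinder $\{|X|<1\}\times(\R/4\mathbb Z)$, solve
\begin{equation}\label{dil}
\divg_X(\sigma\nabla_X\Phi_2)+\partial_Y^2\Phi_2=0,\qquad\Phi_2=\phi\ \text{ on }|X|=1 .
\end{equation}
Norms in this step and the next are taken in the rescaled variables. We have
\[
\|\nabla_X\sigma\|_{L^p}\le Cl'\cM/\lambda,\qquad\|\partial_Y\sigma\|_{L^p}\le Cw'\cM/\lambda .
\]
By \eqref{tiny} and the smallness of $A-I$, the operator in \eqref{dil} is a small perturbation of the Laplacian in $W^{1,p}$. The Dirichlet $W^{2,p}$ estimate and \eqref{phi} give
\[
\|\Phi_2-\phi\|_{W^{2,p}}\le Cl'^2\cM,\qquad|\nabla_X\Phi_2|\le Cl'\lambda .
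\]
The function $V=\partial_Y\Phi_2$ vanishes on $|X|=1$ and solves
\[
\divg_X(\sigma\nabla_XV)+\partial_Y^2V=-\divg_X\big((\partial_Y\sigma)\nabla_X\Phi_2\big).
\]
The $W^{1,p}$ estimate therefore gives the better bound $\|\nabla_{X,Y}V\|_{L^p}\le Cw'l'\cM$. In the original variables, these estimates say
\[
\|\nabla\nabla'\Phi_2\|_{E'}+R'^{-1}\|\partial_y^2\Phi_2\|_{E'}\le C\cM .
\]
Equation \eqref{dil} reads $R'\Delta_{e'}\Phi_2=-R'^{-1}\partial_y^2\Phi_2$. Thus $\Phi'=\Phi_2+\kappa y$ satisfies the first bound in \eqref{goal}.

{\bf Step 3. Comparison.} By uniqueness, $\Phi_2$ is even about $Y=\pm1$. Let $g=\Phi'-\Phi_1$. For test functions $\chi$ on $\{|X|<1,\ |Y|<1\}$ that vanish on $|X|=1$,
\[
\int\sigma\nabla_Xg\cdot\nabla_X\chi+\partial_Yg\,\partial_Y\chi=\int l'^2(\Delta_{e'}\Phi_1)\chi-\partial_Y(\Phi_1-\kappa y)\,\partial_Y\chi .
\]
By Step 1, both data on the right have $L^p$ norm at most $C\Gamma^3\cM w'l'$. The boundary values of $g$ on $|X|=1$ are bounded by \eqref{phi}. The maximum principle \cite[Theorem 8.16]{GT}, applied after even reflection, proves the second bound in \eqref{goal}.

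{\bf Step 4. Conclusion.} For $\ve_0$ small, \eqref{tiny} and \eqref{goal} give $|\Phi'-\Phi_1|\le t'$. By \eqref{newconc} and the comparability of $\cD'$ with $\cD$, the fraction of the new mass outside $\frac18E'$ is at most $C\Gamma^9e^{-4t'}$. This is at most $e^{-t'}$ because $t_0$ is large. So $(E',t',\Phi',H')$ is a configuration.

For $\eta$ small, $\omega'\le\omega/2$, and \eqref{gain} and \eqref{goal} give the stated alternatives for $\ve'/t'$. Finally, $\nabla\Phi'$ and $\nabla\Phi_1$ oscillate by at most $Ct'/w'$ on $E'$, and the two functions differ by at most $t'$. Their gradients therefore differ by at most $Ct'/w'\le C\omega$. Together with \eqref{morrey} and \eqref{lin}, this gives $|\nabla\Phi'(x_{E'})-\nabla\Phi(x_E)|\le C_1\omega$. \qed

\section{A Carleman estimate on a plate}\label{s:carl}

In this section constants may depend on $p$ and $\varkappa$, but not on $\delta$. We write $|U|_\lambda=|\nabla U|+\lambda|U|$.

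\begin{lemma}\label{carl}
Let $\delta$ be sufficiently small. Suppose that a weight on $E$ satisfies
\[
|A-I|\le\delta,\quad\ve\le\delta,\quad(1+|H|l^2)/w\le\delta\lambda,\quad|\nabla\Phi(x_E)-\lambda\n|\le\delta\lambda .
\]
Then every $U\in H^2$ supported in $\frac14E$ satisfies
\begin{multline*}
\Big\|e^{\Phi+\Psi}\Big(\frac{|U|_\lambda}l+\frac{|U|}{w^2}+\frac{|Ae\cdot\nabla U|}w+\frac{W|U|_\lambda}\delta\Big)\Big\|_2\\
\le C\big\|e^{\Phi+\Psi}A:\nabla^2U\big\|_2 .
\end{multline*}
\end{lemma}

\begin{proof}
We may take $U$ real, $x_E=0$ and $e=e_3$. Put $\cM=\|f\|_E$, $M=\cM/\lambda$ and $q=|H|$. Then
\begin{equation}\label{sizes}
wl\cM\le\delta,\qquad\lambda w\ge\delta^{-1},\qquad ql^2\le\delta\lambda w,\qquad q\le\delta^2\lambda^2 .
\end{equation}

{\bf Step 1. Isothermal coordinates on a slice.} Choose $|y_0|<w$ with $\|f(\cdot,y_0)\|_D\le\cM$ and with the usual Sobolev restriction properties. Let $A_0$ and $\sigma_0$ be the restrictions of $A$ and $\sigma_e$ to this slice, regarded as functions of $x'$. Then
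\[
\|\nabla A_0\|_D\le CM,\qquad\|A-A_0\|_E\le CwM .
\]
Let $\phi$ solve $\divg(\sigma_0\nabla\phi)=0$ in $D$ with boundary values $\Phi(\cdot,y_0)$, and put $\kappa=\partial_y\Phi(0)$. We have $\|\Delta_e\Phi(\cdot,y_0)\|_D\le\cM/R$. The $W^{2,p}$ estimate and \eqref{morrey} therefore give
\begin{equation}\label{slice}
\|\nabla^2\phi\|_D\le C\cM,\qquad|\Phi-\phi-\kappa(y-y_0)|\le Cwl\cM .
\end{equation}

We distinguish the \emph{tangential case} $|\kappa|\le\lambda/2$ from the \emph{transversal case} $|\kappa|>\lambda/2$. In the first, $|\nabla\phi(0)|\ge\lambda/2$. We rotate $x'$ so that this gradient points along $x_1$, and put $\zeta_1=\phi/|\nabla\phi(0)|$. In the second, let $\zeta_1$ solve the same equation as $\phi$, with boundary values $x_1$.

Define $\nabla\zeta_2$ by rotating $\sigma_0\nabla\zeta_1$ through $\pi/2$, and add constants so that $\zeta=(\zeta_1,\zeta_2)$ vanishes at $0$. Then
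\[
\nabla\zeta=I+O(\delta),\qquad\|\nabla^2\zeta\|_D\le CM .
\]
Since $\det\sigma_0=1$, we have $\nabla\zeta\,(A_0)_e\,\nabla\zeta^T=\gamma I$ for a scalar $\gamma=1+O(\delta)$. The function $\tilde\phi=\phi\circ\zeta^{-1}$ is harmonic. It is affine in the tangential case. In the transversal case its gradient oscillates by at most $Cl\cM$, so $|\nabla^2\tilde\phi|\le C\delta/(wl)$ on $\frac34D$.

{\bf Step 2. Coordinates on the plate.} Write $A_0e=(\beta,\beta_3)$ with $\beta\in\R^2$, and set
\[
N_0=\big(-\nabla\zeta\,\beta/\beta_3,\ \sqrt{\gamma/\beta_3}\,\big).
\]
Let $J$ be the matrix with columns $(\partial_1\zeta,0)$, $(\partial_2\zeta,0)$ and $N_0$. Direct multiplication gives
\[
JA_0J^T=\gamma I,\qquad JA_0e=\sqrt{\gamma\beta_3}\,e_3 .
\]
Let $N$ be a mollification of $N_0$ at scale $w/10$, and define on $\frac34E$
\[
z(x)=(\zeta(x'),0)+yN(x').
\]
Since $\|\nabla N_0\|_D\le CM$, we have on this set
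\[
\|\nabla z-J\|_{\frac34E}\le CwM,\quad\|\nabla^2z\|_{\frac34E}\le CM,\quad|\nabla z-J|+\osc\nabla z\le ClM .
\]
In particular $\nabla z=I+O(\delta)$ and $z_3=(1+O(\delta))y$. So $z$ is bi-Lipschitz, $z(\frac14E)\subset\frac13E$, and $z(\frac34E)\supset\frac12E$. For $\tilde U=U\circ z^{-1}$,
\begin{equation}\label{change}
\begin{aligned}
\gamma^{-1}A:\nabla^2U&=\Delta\tilde U+a:\nabla^2\tilde U+b\cdot\nabla\tilde U,\\
Ae\cdot\nabla U&=\sqrt{\gamma\beta_3}\,\partial_3\tilde U+a'\cdot\nabla\tilde U .
\end{aligned}
\end{equation}
On $\frac12E$ the coefficients satisfy
\begin{equation}\label{ab}
\|\nabla a\|_{\frac12E}+w^{-1}\|a\|_{\frac12E}+l^{-1}\sup|a|+\|b\|_{\frac12E}\le CM .
\end{equation}
The same bounds hold with $a'$ in place of $a$, and with $W\circ z^{-1}$ in place of $b$.

The gradient of $\tilde\phi$ oscillates by $O(l\cM)$, and $N$ by $O(lM)$. Hence \eqref{slice} shows that, on $\frac14E$,
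\[
\Phi=\tilde\phi(z')+\kappa'z_3+\text{const}+O(wl\cM),\qquad\kappa'=\kappa+O(\delta\lambda).
\]
Also $z=\nabla z(0)x+O(l^2M)$. Thus $\Psi=\frac12\tilde Hz\cdot z+O(ql^3M)$, with a constant matrix $\tilde H=H+O(\delta q)$. By \eqref{sizes}, both errors are bounded. We may therefore replace $\Phi+\Psi$ by
\[
\varphi(z)=\tilde\phi(z')+\kappa'z_3+\tfrac12\tilde Hz\cdot z+\tfrac12\big(|z'|^2/l^2+z_3^2/w^2\big).
\]
On $\frac12E$, $\nabla\varphi=\lambda\n+O(\delta\lambda)$, $|\nabla^2\varphi|\le C\delta^2\lambda^2$, and $\Delta\varphi$ is constant.

{\bf Step 3. The estimate for the Laplacian.} Put
\[
v=e^\varphi\tilde U,\qquad\mathcal N=\|e^\varphi\Delta\tilde U\|_2,\qquad S=\Delta+|\nabla\varphi|^2,\qquad Q=2\nabla\varphi\cdot\nabla+\Delta\varphi .
\]
Then $e^\varphi\Delta\tilde U=Sv-Qv$, and integration by parts gives
\[
\mathcal N^2=\|Sv\|_2^2+\|Qv\|_2^2+4\int\nabla^2\varphi\nabla v\cdot\nabla v+(\nabla^2\varphi\nabla\varphi\cdot\nabla\varphi)v^2 .
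\]
We estimate the three parts of $\nabla^2\varphi$ separately.

Let $m=H\n\cdot\n-\varkappa q/2$. Since $H\in\mathcal C$, for all $\xi\in\R^3$ we have
\[
(\tilde H+mI)\xi\cdot\xi\ge cq|\xi|^2-Cq(\n\cdot\xi)^2,\qquad(\tilde H-mI)\nabla\varphi\cdot\nabla\varphi\ge cq\lambda^2 .
\]
Moreover,
\[
\int|\nabla v|^2-|\nabla\varphi|^2v^2=-\int vSv,\qquad|\n\cdot\nabla v|\le C\lambda^{-1}|Qv|+C\delta|v|_\lambda .
\]
As $q\le\delta^2\lambda^2$, the contribution of $\tilde H$ is at least
\[
cq\||v|_\lambda\|_2^2-C\delta(\|Sv\|_2^2+\|Qv\|_2^2).
\]
The last term in $\varphi$ contributes at least
\[
cl^{-2}\||v|_\lambda\|_2^2+cw^{-2}(\|\partial_3v\|_2^2+\|v\partial_3\varphi\|_2^2).
\]
The Hessian of $\tilde\phi$ occurs only in the transversal case, where it costs at most $C\delta w^{-2}\||v|_\lambda\|_2^2$. In that case $|\partial_3\varphi|\ge\lambda/4$. Since $\||v|_\lambda\|_2\le C(\lambda\|v\|_2+\lambda^{-1}\|Sv\|_2)$, the positive terms then control $w^{-2}\||v|_\lambda\|_2^2$ and absorb the cost.

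Put $\varrho=1+l\sqrt q$. Using also Poincar\'e's inequality in $z_3$, we conclude that
\begin{multline}\label{lap}
\|Sv\|_2+\|Qv\|_2+\varrho l^{-1}\||v|_\lambda\|_2\\
+w^{-1}(\|\partial_3v\|_2+\|v\partial_3\varphi\|_2)+w^{-2}\|v\|_2\le C\mathcal N .
\end{multline}
In the transversal case we have in addition $w^{-1}\||v|_\lambda\|_2\le C\mathcal N$.

Let $k=\nabla\varphi(0)$, and write $\nabla\varphi=k+g+z_3w^{-2}e_3$. Then $|g|\le C\varrho^2/l$ in the tangential case, and $|g|\le C(\varrho^2/l+1/w)$ in the transversal case. In both cases $\||g|\,|v|_\lambda\|_2\le C\varrho\mathcal N$. Inserting this decomposition into $Q$ and $S$ and using \eqref{lap}, we obtain
\begin{equation}\label{const}
\|k\cdot\nabla v\|_2+\|(\Delta+|k|^2)v\|_2\le C\varrho\mathcal N .
\end{equation}

{\bf Step 4. The perturbation.} We claim that \eqref{ab} implies
\begin{equation}\label{pert}
\big\||a|(|\nabla^2v|+\lambda|v|_\lambda)\big\|_2+\big\||b|\,|v|_\lambda\big\|_2\le C\delta\mathcal N .
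\end{equation}
Multiply $a$ and $b$ by a cutoff adapted to $\frac12E$ and equal to one on $\frac13E$. This preserves \eqref{ab}. Split $v=v_1+v_2$, where $v_1$ contains the frequencies $|\xi|\le10\lambda$.

By \eqref{const} and Sobolev's inequality,
\[
\|\nabla^2v_2\|_2+\lambda\||v_2|_\lambda\|_2+\||v_2|_\lambda\|_{L^6}\le C\varrho\mathcal N .
\]
We have $\sup|a|+\|b\|_{L^3}\le ClM$, and $lM\varrho\le C\delta$ by \eqref{sizes}. This proves \eqref{pert} for $v_2$.

Let $V$ be a component of $\lambda^{-j}\nabla^jv_1$, $j\le2$, and let $\partial$ denote differentiation in the direction $k/|k|$. By \eqref{lap} and \eqref{const},
\begin{equation}\label{interp}
\|V\|_2^{2/3}\|\partial V\|_2^{1/3}\le C\lambda^{-1}l^{2/3}\mathcal N .
\end{equation}
Write $L^rL^s$ for the mixed norm that is $L^s$ on lines parallel to $k$ and $L^r$ in the two other variables. The Gagliardo--Nirenberg inequalities in one and two dimensions give
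\begin{gather*}
\|V\|_{L^2L^6}\le C\|V\|_2^{2/3}\|\partial V\|_2^{1/3},\\
\|a\|_{L^\infty L^3}\le C\|a\|_{L^3}^{1/3}\|\nabla a\|_{L^3}^{2/3}\le CMw^{1/3}(wl^2)^{1/3}.
\end{gather*}
Consequently
\[
\lambda^2\|aV\|_2\le C\lambda M(wl^2)^{2/3}\mathcal N=C\ve\mathcal N .
\]
The anisotropic Sobolev inequality $\|V\|_{L^6}\le C\|\partial V\|_2^{1/3}\|\nabla V\|_2^{2/3}$, together with $\|\nabla V\|_2\le C\lambda\|V\|_2$ and \eqref{interp}, gives
\[
\lambda\|bV\|_2\le C\lambda^{2/3}M(wl^2)^{1/3}l^{2/3}\mathcal N=C\ve(\lambda w)^{-1/3}\mathcal N .
\]
This proves \eqref{pert}.

{\bf Step 5. Conclusion.} We have $e^\varphi|\nabla^2\tilde U|\le C(|\nabla^2v|+\lambda|v|_\lambda)$ and $e^\varphi|\tilde U|_\lambda\le C|v|_\lambda$. By \eqref{change} and \eqref{pert}, for small $\delta$,
\[
\mathcal N\le C\|e^{\Phi+\Psi}A:\nabla^2U\|_2,
\]
after normalizing the additive constant in $\Phi$. The first two terms in the lemma are bounded by \eqref{lap}. The third is bounded by the second identity in \eqref{change}, by \eqref{lap}, and by \eqref{pert} for $a'$, since $w^{-1}\le\lambda$. The last is bounded by \eqref{pert} with $W\circ z^{-1}$ in place of $b$.
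\end{proof}

\subsection{Proof of Proposition \ref{last}}

Suppose that such a configuration exists. Let $\chi$ be a smooth cutoff adapted to $E$, equal to one on $\frac18E$ and supported in $\frac14E$. For $U=\chi u$, inequality \eqref{ineq} gives
\[
|A:\nabla^2U|\le W|U|_\lambda+W|\nabla\chi||u|+2|A\nabla\chi\cdot\nabla u|+C|\nabla^2\chi||u| .
\]
We have $|\nabla\chi|\le C/w$, $|\nabla^2\chi|\le C/w^2$, and
\[
|A\nabla\chi\cdot\nabla u|\le Cw^{-1}|Ae\cdot\nabla u|+Cl^{-1}|\nabla u| .
\]
Thus the last three terms are supported in $E\setminus\frac18E$ and are bounded there by $Cl^{-1}\cD$.

Apply Lemma \ref{carl}. The term $W|U|_\lambda$ is absorbed when $\delta$ is small. On $\frac18E$, the expression in parentheses on the left side of the lemma is at least $cl^{-1}t^{-1/2}\cD$. Therefore
\[
\int_{\frac18E}e^{2\Phi+2\Psi}\cD^2\le Ct\int_{E\setminus\frac18E}e^{2\Phi+2\Psi}\cD^2 .
\]
By Definition \ref{conf}, this implies $1-e^{-t}\le Cte^{-t}$, which is false for $t\ge t_1$. \qed

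\end{document}
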